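# Classification by means of an injective link

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two II₁ factors which are each other's relative commutant in an injective von Neumann algebra become anti-isomorphic on tensoring with the hyperfinite II₁ factor $R$. We prove this, and its analogue for inclusions of arbitrary index, by an approximate intertwining argument. Injectivity is required only of an algebra linking the two objects. When the link is coarse, no tensoring is needed. As an application, a locally compact quantum group with trivial scaling group which satisfies a quasi-central Reiter condition has at most one trace-preserving strictly outer action on $R$, up to cocycle conjugacy.

**1.** This note pursues a suggestion of Elliott [4], that the approximate intertwining argument should serve to classify von Neumann algebras, and also actions up to cocycle conjugacy. The consequence for von Neumann algebras obtained in [4] is a case of the Murray–von Neumann uniqueness theorem.

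To go further, one needs an existence theorem and a uniqueness theorem to feed into the argument. The symmetries of $R$ have been classified one class at a time: discrete amenable groups by Ocneanu [14], amenable subfactors of finite index by Popa [15], compact Kac algebras with amenable dual by Masuda and Tomatsu [12], amenable groups with a compact open subgroup by Nishihara [13], and flows with full Connes spectrum by Houdayer and Marrakchi [7]. We shall give a single condition which supplies both theorems. It mentions neither a group nor an index, and the algebras being classified need not be injective.

All Hilbert spaces and preduals are separable, except those of ultrapowers. An *inclusion* $M\subset\mathcal M$ consists of a II₁ factor $M$, contained unitally in a von Neumann algebra $\mathcal M$ with a specified faithful normal tracial state $\tau$. We write $E_M$ for the trace-preserving expectation and $e_M$ for the Jones projection. An isomorphism of inclusions is a trace-preserving isomorphism of the large algebras which matches the small ones.

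A *link* from $M\subset\mathcal M$ to $N\subset\mathcal N$ consists of a Hilbert $\mathcal M$-$\mathcal N$-bimodule $\mathcal L$, a non-zero projection $e$ on $\mathcal L$, and a von Neumann algebra $Q$ on $\mathcal L$ commuting with $\mathcal M$, $\mathcal N^{\rm op}$ and $e$. With $\mathcal K=e\mathcal L$, we require the following.

(L1) For $a\in\mathcal M$ and $b\in\mathcal N$ we have $eae=E_M(a)e$ and $eb^{\rm op}e=E_N(b)^{\rm op}e$. Both $\mathcal M\mathcal K$ and $\mathcal K\mathcal N$ are total in $\mathcal L$.

(L2) On the $M$-$N$-bimodule $\mathcal K$, we have $(Q\vee N^{\rm op})'=M$ and $(Q\vee M)'=N^{\rm op}$.

Call the link *injective* if $Q$ is injective. Call it *coarse* if $\mathcal K$ is contained in a multiple of $L^2(M)\otimes L^2(N)$.

The main result, Theorem 4, is that **two inclusions joined by an injective link are isomorphic after tensoring with $R$, and are isomorphic as they stand if the link is also coarse.** In the second case the isomorphism respects every relation that holds in the link. This is what yields the cocycle conjugacy of quantum group actions in Theorem 6.

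The definition is modelled on Popa's symmetric enveloping algebra [16] and the construction of Longo and Rehren [10]. The proof borrows three ideas. Haagerup [6] used Schwartz's property P to produce almost invariant elements. He also passed, in [5], from a family of almost intertwining operators to a single unitary. Finally, Connes [2] obtained almost invariant projections from a hypertrace.

**2.** Let us fix a link. Replacing it by $(\mathcal L\otimes\ell^2,e\otimes1,Q\bar\otimes B(\ell^2))$ affects neither hypotheses nor conclusions. We may therefore identify it with the direct sum of countably many copies of itself. The definition is symmetric, so each statement below has a mirror image, with left and right exchanged.

By (L1), $\mathcal L=\mathcal K\otimes_NL^2(\mathcal N)$. As right modules we may thus write $\mathcal K=\ell^2\otimes L^2(N)$ and $\mathcal L=\ell^2\otimes L^2(\mathcal N)$, with $e=1\otimes e_N$. Put
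$$P=B(\ell^2)\bar\otimes N\ \subset\ \mathcal P=B(\ell^2)\bar\otimes\mathcal N .$$
Then $\mathcal P$ is the commutant of the right action, and $P$ is the commutant of $e$ in $\mathcal P$. The expectation $E_P$ preserving the canonical trace $\operatorname{Tr}$ satisfies $eTe=E_P(T)e$, and it restricts to $E_M$ on $\mathcal M$. Condition (L2) says that
$$Q'\cap P=M,\qquad Q\vee M=P. \tag{1}$$
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of right $\mathcal N$-linear operators refer to the canonical trace.

Vectors will take the place of the morphisms of [4]. Call $\zeta\in\mathcal K$ *tracial* if $\langle x\zeta,\zeta\rangle=\tau(x)$ and $\langle\zeta y,\zeta\rangle=\tau(y)$ for $x\in M$ and $y\in N$. By (L1) the same then holds on $\mathcal M$ and $\mathcal N$. The map $v_\zeta:b\mapsto\zeta b$ is an isometry $L^2(\mathcal N)\to\mathcal L$ with $ev_\zeta=v_\zeta e_N$. Set
$$\Theta_\zeta(a)=v_\zeta^*av_\zeta,\qquad d_\zeta(a)=\operatorname{dist}(a\zeta,\zeta\mathcal N).$$
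The map $\Theta_\zeta:\mathcal M\to\mathcal N$ is unital, completely positive and trace-preserving, and takes $M$ into $N$. Denote the mirror images by $\Theta'_\zeta:\mathcal N\to\mathcal M$ and $d'_\zeta$. By Pythagoras,
$$\|a\zeta-\zeta b\|^2=d_\zeta(a)^2+\|\Theta_\zeta(a)-b\|_2^2=d'_\zeta(b)^2+\|a-\Theta'_\zeta(b)\|_2^2. \tag{2}$$

We need two standard facts. First, an injective algebra $Q$ is approximately finite-dimensional ([2]; [19, Chapter XVI]). It therefore has *property P*: for every operator $T$, the weakly closed convex hull of $\{u^*Tu:u\in U(Q)\}$ meets $Q'$.

Second, let $T$ be self-adjoint with support $q$ of finite trace, let $c$ be bounded, and let $f$ be 1-Lipschitz with $f(0)=0$. Then
$$\|[f(T),c]\|_2\le\|[T,c]\|_2. \tag{3}$$
(Subtract $(1-q)c(1-q)$ from $c$, so that $c\in L^2$, and apply the spectral theorem to left and right multiplication by $T$.)

Fix a free ultrafilter $\omega$. Put $B=M_d(N)\subset\mathcal B=M_d(\mathcal N)$, with the trace of total mass $d$.

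**2.1. Lemma.** *Suppose that the link is injective. Let $v_n:L^2(\mathcal N)^{\oplus d}\to\mathcal L$ be right $\mathcal N$-linear isometries with $ev_n=v_ne_N$. For countably many indices $i$, let $a_{i,n}\in\mathcal M$ and $b_{i,n}\in\mathcal B$ be self-adjoint contractions with*
$$\lim_{n\to\omega}\|a_{i,n}v_n-v_nb_{i,n}\|_2=0 .$$
*Let $\mathcal C\subset B^\omega$ be the relative commutant of the elements $(b_{i,n})_n\in\mathcal B^\omega$. Let $y=(y_n)\in B^\omega$, and suppose that the functionals $x\mapsto\operatorname{Tr}(xv_ny_nv_n^*)$ on $M$ tend to zero in norm along $\omega$. Then $\operatorname{Tr}(yz)=0$ for all $z\in\mathcal C'\cap B^\omega$.*

*Proof.* Fix $n$ and omit it from the notation. Put $\rho=vyv^*\in L^1(P)$, and let $\eta$ be the norm of $\operatorname{Tr}(\rho\,\cdot)$ on $M$. There is a convex combination, with $u_l\in U(Q)$, such that
$$\Big\|\sum_{l=1}^m t_lu_l\rho u_l^*\Big\|_1\le\eta+1/n .$$
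Otherwise, the Hahn–Banach theorem gives a contraction $T\in P$ with $\operatorname{Re}\operatorname{Tr}(\rho u^*Tu)\ge\eta+1/n$ for all $u\in U(Q)$. Property P and (1) then give a contraction $T_0\in M$ with $\operatorname{Re}\operatorname{Tr}(\rho T_0)>\eta$, which is absurd.

Consider the row $V=(t_1^{1/2}u_1v,\dots,t_m^{1/2}u_mv)$. Since $Q$ commutes with $e$, we have $V^*V\in M_m\otimes B$. Expand $|V|=\sum_kE_k\otimes s_k$, where $(E_k)$ is a self-adjoint orthonormal basis of $M_m$ for the unnormalized trace. The $s_k\in B$ are self-adjoint, and
$$\sum_ks_k^2=1,\qquad\Big\|\sum_ks_kys_k\Big\|_1\le\eta+\frac1n,\qquad\sum_k\|[s_k,b_i]\|_2^2\le2\|a_iv-vb_i\|_2^2. \tag{4}$$
Indeed, the first sum is the partial trace of $V^*V$. The second is the partial trace of $|V|(1\otimes y)|V|$, which has the same $L^1$-norm as $V(1\otimes y)V^*=\sum t_lu_l\rho u_l^*$. For the third, note that $\|a_iV-V(1\otimes b_i)\|_2=\|a_iv-vb_i\|_2$, because $Q$ commutes with $\mathcal M$. Now apply (3) with
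$$f(t)=|t|,\qquad T=\begin{pmatrix}0&V\\V^*&0\end{pmatrix},\qquad c=a_i\oplus(1\otimes b_i).$$

Put $X=\sum_k\varepsilon_ks_k$, with independent uniform random signs $\varepsilon_k$. Since $\operatorname{Tr}(s_ks_ls_ks_l)\le\operatorname{Tr}(s_k^2s_l^2)$, we have $\mathbb E\operatorname{Tr}(X^4)\le3d$. Let $X^C$ be the truncation of $X$ to $[-C,C]$. Then, using (3),
$$\mathbb E\|X-X^C\|_2^2\le3d/C^2,\qquad\mathbb E\|[X^C,b_i]\|_2^2\le\sum_k\|[s_k,b_i]\|_2^2 .$$

Now restore $n$, and let $z=(z_n)\in\mathcal C'\cap B^\omega$, with $\|z_n\|\le1$. We claim that
$$\lim_\omega\mathbb E\|[X_n^C,z_n]\|_2^2=0 .$$
If not, these uniformly bounded random variables exceed a fixed positive number with probability bounded below, for $\omega$-almost all $n$. On the other hand, $\sum_i2^{-i}\|[X_n^C,b_{i,n}]\|_2^2$ tends to zero in mean along $\omega$. By Markov's inequality, a suitable choice of signs for each $n$ then gives an element $(X_n^C)$ of $\mathcal C$ not commuting with $z$. This proves the claim.

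It follows that, for every $C$,
$$\lim_\omega\sum_k\|[s_{k,n},z_n]\|_2^2=\lim_\omega\mathbb E\|[X_n,z_n]\|_2^2\le12d/C^2 ,$$
and so this limit is zero. Since $z_n-\sum_ks_{k,n}z_ns_{k,n}=\sum_ks_{k,n}[s_{k,n},z_n]$, this difference tends to zero in $\|\cdot\|_2$. Hence, by (4),
$$\operatorname{Tr}(yz)=\lim_\omega\operatorname{Tr}\Big(z_n\sum_ks_{k,n}y_ns_{k,n}\Big)=0.\qquad\square$$

This gives the uniqueness theorem. It will matter that $\delta$ depends on the number of elements $a_i$ and not on the elements themselves.

**Theorem.** *Suppose that the link is injective. For each $r\in\mathbb N$ and $\epsilon>0$ there is $\delta>0$ with the following property. Let $a_1,\dots,a_r\in\mathcal M$ be self-adjoint contractions, and let $\zeta,\zeta'$ be tracial vectors with $d_\zeta(a_i)<\delta$ and $d_{\zeta'}(a_i)<\delta$ for all $i$. Then there is a unitary $u\in N$ such that*
$$\|a_i\zeta'u-\zeta'u\,\Theta_\zeta(a_i)\|<\epsilon\qquad(1\le i\le r).$$

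*Proof.* Suppose that $a_{i,n},\zeta_n,\zeta_n'$ is a counterexample for $\delta=1/n$. Apply Lemma 2.1 in $\mathcal L\oplus\mathcal L$, with $d=2$ and
$$v_n=v_{\zeta_n}\oplus v_{\zeta'_n},\qquad b_{i,n}=\Theta_{\zeta_n}(a_{i,n})\oplus\Theta_{\zeta'_n}(a_{i,n}),\qquad y=e_{11}-e_{22}.$$
The functionals in the lemma vanish, since the vectors are tracial.

The projections $e_{11}$ and $e_{22}$ belong to $\mathcal C$, and by the lemma they have the same centre-valued trace there. They are therefore equivalent in $\mathcal C$. In other words, there are unitaries $u_n\in N$ with
$$\|\Theta_{\zeta'_n}(a_{i,n})u_n-u_n\Theta_{\zeta_n}(a_{i,n})\|_2\to0$$
along $\omega$. As $\|a_{i,n}\zeta_n'-\zeta_n'\Theta_{\zeta'_n}(a_{i,n})\|<1/n$, this is a contradiction. $\square$

**3.** We turn to existence. For $\zeta\in\mathcal K$, let $l(\zeta)\in L^1(M)$ and $r(\zeta)\in L^1(N)$ be the densities of its left and right vector functionals.

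**3.1. Lemma.** *If $l(\zeta)$ and $r(\zeta)$ are sufficiently close to $1$ in $L^1$, then $\zeta\oplus0$ is as close as desired to a tracial vector of $\mathcal K^{\oplus\infty}$.*

*Proof.* Put $g(t)=\min(1,t^{-1/2})$ and $\zeta_0=g(l(\zeta))\,\zeta\,g(r(\zeta))$. Both densities of $\zeta_0$ are at most $1$, and
$$\|\zeta-\zeta_0\|\le\|l(\zeta)-1\|_1^{1/2}+\|r(\zeta)-1\|_1^{1/2}.$$
Choose a maximal family of further non-zero vectors $\zeta_j$ with $\sum_{j\ge0}l(\zeta_j)\le1$ and $\sum_{j\ge0}r(\zeta_j)\le1$. It is countable.

The two remainders have the same trace. If they are non-zero, they majorize positive multiples of non-zero projections $p\in M$ and $q\in N$. As $M$ and $N$ are factors, $p\mathcal Kq\ne0$. Cutting a non-zero vector of this space by spectral projections of its densities gives one with bounded densities. A small multiple of it contradicts maximality.

Thus $\bigoplus\zeta_j$ is tracial, and $\sum_{j\geq1}\|\zeta_j\|^2=1-\|\zeta_0\|^2$ is small. $\square$

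**3.2. Lemma.** *Suppose that the link is injective. For a finite set $F\subset U(\mathcal M)$ and $\epsilon>0$, there is a positive $h\in P$, with finite rational spectrum and support of finite trace, such that*
$$\|[a,h^{1/2}]\|_2<\epsilon\quad(a\in F),\qquad\|\operatorname{Tr}(h\,\cdot)|_M-\tau\|<\epsilon .$$

*Proof.* Let us first show that $\mathcal A=Q'\cap\mathcal P$ equals $\mathcal M$. By (1), $E_P$ maps $\mathcal A$ onto $M$. Hence $\psi=\tau\circ E_P$ is a faithful normal state of $\mathcal A$, and $T\otimes\zeta\mapsto T\zeta$ is an isometry $L^2(\mathcal A,\psi)\otimes_M\mathcal K\to\mathcal L$. By (L1), it is already surjective on $L^2(\mathcal M)\otimes_M\mathcal K$. So $L^2(\mathcal A,\psi)=L^2(\mathcal M)$. On this space, $\hat1$ is a separating trace vector for $\mathcal M'$ and is cyclic for the subalgebra $\mathcal A'$. Hence $\mathcal A'=\mathcal M'$.

The algebra $Q'$ is injective, and contains $\mathcal M$, $\mathcal N^{\rm op}$ and $e$. A conditional expectation $\Phi:B(\mathcal L)\to Q'$ therefore maps $\mathcal P$ onto $\mathcal A=\mathcal M$, and satisfies $\Phi E_P=E_M\Phi$ on $\mathcal P$. So the state $\tau\circ\Phi$ of $\mathcal P$ is $\mathcal M$-central and $E_P$-invariant, and it extends $\tau$.

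By $E_P$-invariance, this state is a weak* limit of states $\operatorname{Tr}(h\,\cdot)$ with $h\in L^1(P)_+$. Passing to convex combinations, we can make $\|aha^*-h\|_1$, for $a\in F$, and $\|\operatorname{Tr}(h\,\cdot)|_M-\tau\|$ arbitrarily small. The Powers–Størmer inequality and a small perturbation of $h$ finish the proof. $\square$

A tracial vector corresponds to a projection of trace one, whereas the spectral projections of $h$ may be very large. In the coarse case, the link itself provides the means of cutting them down.

**3.3. Lemma.** *If the link is injective and coarse, then $\mathcal M'\cap M^\omega$ is a II₁ factor.*

*Proof.* We have $\mathcal K=L^2(M)\otimes\ell^2\otimes L^2(N)$, so that
$$P=P_1\bar\otimes N,\qquad\mathcal P=P_1\bar\otimes\mathcal N,\qquad M\subset P_1=B(L^2(M)\otimes\ell^2). \tag{5}$$
Consider the $\mathcal M$-bimodule $L^2(\mathcal P)$, the projection onto $L^2(P)$, and the algebra $Q_2$ generated by left and right multiplication by $Q$. These form a link from $M\subset\mathcal M$ to itself.

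Indeed, as left modules $L^2(P)\subset L^2(\mathcal P)$ is a multiple of $\mathcal K\subset\mathcal L$. Together with taking adjoints, this gives (L1). The right multiplications by $Q$ and $M$ generate those by $P$, so (L2) follows from (1). The new link is coarse by (5). It is injective because $Q_2$ is generated by two commuting approximately finite-dimensional algebras.

Apply Lemma 3.1 to the vectors $h^{1/2}\in L^2(P)$ of Lemma 3.2. We obtain tracial vectors $\zeta_j$, in a multiple of the new link, with $\|a\zeta_j-\zeta_ja\|\to0$ for all $a\in\mathcal M$.

Put $\mathcal C=\mathcal M'\cap M^\omega$. Let $z=(z_n)\in\mathcal C'\cap M^\omega$ be orthogonal to $M$, so that $z_n\to0$ weakly along $\omega$. By coarseness, $x\otimes y^{\rm op}\mapsto\langle x\zeta_jy,\zeta_j\rangle$ is normal on $M\bar\otimes M^{\rm op}$. It is thus a norm limit of sums of product functionals. So, for fixed $j$, the functionals $x\mapsto\langle x\zeta_jz_n^*,\zeta_j\rangle$ tend to zero in norm along $\omega$. This remains true with $j=j(n)$ tending to infinity sufficiently slowly along $\omega$.

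Now use Lemma 2.1 with $d=1$, $v_n=v_{\zeta_{j(n)}}$ and $y=z^*$. Take $a_{i,n}=b_{i,n}=a_i$, where $(a_i)$ is strongly dense in the self-adjoint unit ball of $\mathcal M$. We get $z=0$.

Thus $\mathcal C'\cap M^\omega=M$. The centre of $\mathcal C$ is therefore contained in $M\cap M'=\mathbb C$. If $\mathcal C$ were a matrix algebra, then $M^\omega=\mathcal C\otimes M$ would have separable predual, which is false. $\square$

The *stabilization* of a link is
$$\big(\mathcal L\otimes L^2(R)\otimes L^2(R),\ e\otimes1\otimes1,\ Q\bar\otimes R^{\rm op}\bar\otimes R\big).$$
Let one copy of $R$ act on the left of the first $L^2(R)$, and another on the right of the second. By the commutation theorem for tensor products, this is a link from $M\bar\otimes R\subset\mathcal M\bar\otimes R$ to $N\bar\otimes R\subset\mathcal N\bar\otimes R$. It is injective if the given link is.

**Theorem.** *Consider an injective link which is either coarse or a stabilization. For every finite set $F\subset\mathcal M$ and $\delta>0$, there is a tracial vector $\zeta$ with $d_\zeta(a)<\delta$ for all $a\in F$.*

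*Proof.* As $d_\zeta$ is a seminorm, we may take $F$ to consist of unitaries.

In both cases $P=P_1\bar\otimes N_1$, where $M\subset P_1$ and $N_1$ is a II₁ factor. Moreover, for each $m$ there are projections $f_n\in N_1$ of trace $1/m$ such that
$$\lim_\omega\|[f_n,T]\|_2=0\qquad(T\in L^2(\mathcal P)).$$
In the coarse case, take $N_1=N$, and use (5) and the mirror image of Lemma 3.3. For a stabilization, take for $N_1$ the last copy of $R$, which is a tensor factor of $\mathcal P$, and use a central sequence. As $N_1$ is a factor, $f_n\to1/m$ weakly.

Take $h$ as in Lemma 3.2, with $\epsilon<1$. Write $h=\frac1m\sum_{j=1}^sp_j$, where $p_j=1_{[j/m,\infty)}(h)$. For positive $k,k'\in L^2$, Connes's inequality [2, Section I.2] states that
$$\int_0^\infty\|1_{(t,\infty)}(k^2)-1_{(t,\infty)}(k'^2)\|_2^2\,dt\le\|k-k'\|_2\|k+k'\|_2 .$$
With $k=h^{1/2}$ and $k'=aka^*$, it gives $\frac1m\sum_j\|[a,p_j]\|_2^2\le3\epsilon$ for $a\in F$.

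Put $q_n=\bigoplus_jp_jf_np_j$, acting on $\mathcal L^{\oplus s}$. All limits below are along $\omega$. We have $p_jf_np_j-p_jf_n\to0$ in $L^1$ and in $L^2$. The supports of the $q_n$ have bounded trace, so the $q_n$ are asymptotically projections in both norms. Also,
$$p_j[a,f_n]=[p_ja,f_n]-[p_j,f_n]a\to0\quad\text{in }L^2,$$
whence
$$\|[a,q_n]\|_2^2\to\frac1m\sum_j\|[a,p_j]\|_2^2 .$$
Approximating $p_j$ in $L^1$ by sums of elementary tensors shows that $({\rm id}\otimes\tau)(p_jf_n)\to\frac1m({\rm id}\otimes\tau)(p_j)$ in $L^1(P_1)$. Hence $\operatorname{Tr}(q_n\,\cdot)|_M\to\operatorname{Tr}(h\,\cdot)|_M$ in norm.

Now $|\operatorname{Tr}(h)-1|<\epsilon$, and $P$ is a II$_\infty$ factor. Adjusting a suitable $q_n$ slightly, we obtain a projection $p\in P$ of trace one for which $\|[a,p]\|_2$, $a\in F$, and $\|\operatorname{Tr}(p\,\cdot)|_M-\tau\|$ are $O(\epsilon^{1/2})$.

Write $p=vv^*$, where $v:L^2(\mathcal N)\to\mathcal L$ is a right $\mathcal N$-linear isometry with $ev=ve_N$. Put $\zeta=v\hat1$. Then $r(\zeta)=1$ and $l(\zeta)$ is close to $1$. For the contraction $b=v^*av$,
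$$\|a\zeta-\zeta b\|=\|(1-p)ap\|_2\le\|[a,p]\|_2 .$$
If $\epsilon$ is small enough, Lemma 3.1 gives the required tracial vector. $\square$

**4.** It remains to intertwine. We follow the pattern of the proof of Theorem 3 of [4], except that the downward and upward arrows now come from vectors of one bimodule, and become homomorphisms only in the limit.

**Theorem.** *Let $(\mathcal L,e,Q)$ be an injective link from $M\subset\mathcal M$ to $N\subset\mathcal N$.*

*(a) The inclusions $M\bar\otimes R\subset\mathcal M\bar\otimes R$ and $N\bar\otimes R\subset\mathcal N\bar\otimes R$ are isomorphic.*

*(b) If the link is coarse, then there is an isomorphism $\theta$ of $M\subset\mathcal M$ onto $N\subset\mathcal N$. It may be chosen so that*
$$a\mapsto\theta(a),\qquad b^{\rm op}\mapsto b^{\rm op},\qquad e\mapsto e_N$$
*extends to a representation $\Pi$ of $C^*(\mathcal M,e,\mathcal N^{\rm op})\subset B(\mathcal L)$ on $L^2(\mathcal N)$.*

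*Proof.* In case (a), replace the link by its stabilization. In either case, Theorems 2 and 3 and their mirror images then apply.

We construct tracial vectors $\zeta_n$, and finite sets of self-adjoint contractions
$$F_1\subset F_3\subset\cdots\subset\mathcal M,\qquad F_2\subset F_4\subset\cdots\subset\mathcal N,$$
with unions $\|\cdot\|_2$-dense in the self-adjoint unit balls. Put $T_n=\Theta_{\zeta_n}$ for odd $n$, and $T_n=\Theta'_{\zeta_n}$ for even $n$. Choose decreasing numbers $\delta_n\le2^{-n}$ such that $\delta_n$ serves in Theorem 2, and in its mirror image, for $|F_n|$ elements and tolerance $2^{-n}$. We arrange the following.

(i) On $F_n$, we have $d_{\zeta_n}<\delta_n$ if $n$ is odd, and $d'_{\zeta_n}<\delta_n$ if $n$ is even.

(ii) $T_n(F_n)\subset F_{n+1}$, and $\|T_{n+1}T_n(a)-a\|_2<2^{1-n}$ for $a\in F_n$.

Theorem 3 provides $\zeta_1$. Suppose that $\zeta_n$ has been chosen, with $n$ odd; the even case is the mirror image. For $a\in F_n$ and $b=T_n(a)$ we have $\|a\zeta_n-\zeta_nb\|<\delta_n$. So, by (2),
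$$d'_{\zeta_n}(b)<\delta_n,\qquad\|\Theta'_{\zeta_n}(b)-a\|_2<\delta_n .$$

Let $F_{n+1}$ contain $F_{n-1}$, $T_n(F_n)$, and the first $n$ terms of a fixed dense sequence. Fix $\delta_{n+1}$, and choose a tracial vector $\zeta$ with $d'_\zeta<\delta_{n+1}$ on $F_{n+1}$. Apply the mirror image of Theorem 2 to $\zeta_n$, $\zeta$ and the set $T_n(F_n)$. It gives a unitary $u\in M$ such that $\zeta_{n+1}=u\zeta$ satisfies
$$\|\Theta'_{\zeta_n}(b)\zeta_{n+1}-\zeta_{n+1}b\|<2^{-n}\qquad(b\in T_n(F_n)).$$
The vector $\zeta_{n+1}$ is tracial, and $d'_{\zeta_{n+1}}=d'_\zeta$. So (i) holds, and (ii) follows from (2).

Each $T_n$ is contractive for $\|\cdot\|_2$. Hence, for $a\in F_n$,
$$\|T_{n+2}a-T_na\|_2\le\|a-T_{n+1}T_na\|_2+\|T_{n+2}T_{n+1}(T_na)-T_na\|_2<3\cdot2^{-n}.$$
The odd and the even maps therefore converge pointwise in $\|\cdot\|_2$, to trace-preserving unital completely positive maps $\theta$ and $\theta'$. By (ii) these are mutually inverse, so they are \*-isomorphisms. As $\theta(M)\subset N$ and $\theta'(N)\subset M$, we have an isomorphism of inclusions.

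By (i) and (2), $\|a\zeta_n-\zeta_n\theta(a)\|\to0$ along the odd integers, for all $a\in\mathcal M$. The map $b\mapsto(\zeta_{2n+1}b)_n$ is thus an isometry of $L^2(\mathcal N)$ into the ultrapower of $\mathcal L$. It intertwines $\theta(a)$, $b^{\rm op}$ and $e_N$ with $a$, $b^{\rm op}$ and $e$. Restriction to its range gives $\Pi$. $\square$

**5. Examples**

**5.1. Commuting factors.** Let $S$ be an injective von Neumann algebra, and let $M,N^{\rm op}\subset S$ be II₁ factors, each of which is the relative commutant of the other. Taking $\mathcal M=M$, $\mathcal N=N$, $e=1$ and $Q=S'$, we obtain
$$M\bar\otimes R\cong N\bar\otimes R .$$
For $S$ a type I factor, this follows from the classical fact that $N$ is an amplification of $M$. That case also shows why the factor $R$ is needed. Injectivity of $S$ cannot be omitted, as $S=M\bar\otimes N^{\rm op}$ shows. On the other hand, $M$ and $N$ themselves may well be non-injective.

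**5.2. Subfactors of arbitrary index.** An isomorphism of inclusions gives an injective link, with $\mathcal L=L^2(\mathcal N)$, $e=e_N$ and $Q=\mathbb C$. Thus, for inclusions which absorb $R$, the existence of an injective link is equivalent to isomorphism.

A link which is not injective still identifies the higher relative commutants. If $T$ is an $M$-bimodule endomorphism of $L^2(\mathcal M)$, then $T\otimes1$ on
$$L^2(\mathcal M)\otimes_M\mathcal K=\mathcal K\otimes_NL^2(\mathcal N)$$
commutes with $N^{\rm op}$ and with $M\vee Q=P$. It is therefore of the form $1\otimes T'$, with $T'$ an $N$-bimodule endomorphism. The argument is symmetric, and applies to tensor powers as well.

In this sense a link is a concrete form of an isomorphism of standard invariants, and Theorem 4(b) is a counterpart for arbitrary index of Popa's classification [15], [16]. We do not claim that, in infinite index, every abstract isomorphism of standard invariants comes from a link.

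**6. Cocycle conjugacy of quantum group actions**

Let $\mathbb G=(A,\Delta)$ be a locally compact quantum group [9], with $A$ acting standardly on $H$. Denote the dual algebra by $\hat A$, and the modular conjugations by $J$ and $\hat J$. Let $V\in\hat A'\bar\otimes A$ be the right regular corepresentation. Then
$$\Delta(a)=V(a\otimes1)V^*,\qquad(J\otimes\hat J)V(J\otimes\hat J)=V^*,$$
and each of $A,A'$ generates $B(H)$ together with each of $\hat A,\hat A'$.

Let $j={\rm Ad}(J\hat J):A\to A'$. The unitary antipode $a\mapsto\hat Ja^*\hat J$ reverses $\Delta$, so the formulas above give $V^*(j(a)\otimes1)V=(j\otimes{\rm id})\Delta^{\rm op}(a)$.

A corepresentation is a unitary $Z$ with $({\rm id}\otimes\Delta)Z=Z_{12}Z_{13}$. Write $Z^r=({\rm id}\otimes j)Z$. Suppose that $Z$ acts on a space with leg label $k$, and that $0$ and $4$ label copies of $H$. Then
$$Z_{k4}Z_{k0}V_{40}=V_{40}Z_{k4},\qquad Z^r_{k4}V_{40}=V_{40}Z_{k0}Z^r_{k4}. \tag{6}$$

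An action $\alpha:M\to M\bar\otimes A$ is *trace-preserving* if $(\tau\otimes{\rm id})\alpha=\tau(\cdot)1$. It is *strictly outer* if $\alpha(M)$ has trivial relative commutant in the crossed product $\alpha(M)\vee(1\otimes\hat A')$; see [21].

We say that $\mathbb G$ satisfies the *quasi-central Reiter condition* if there is a net of unit vectors $\xi_\nu\in H$ such that, for all $\eta\in H$,
$$\|V(\xi_\nu\otimes\eta)-\xi_\nu\otimes\eta\|\to0,\qquad\|V^rV(\eta\otimes\xi_\nu)-\eta\otimes\xi_\nu\|\to0. \tag{7}$$
Conditions of this kind go back to Ruan and Xu [17]. For a group, $V^rV=1$, and (7) is amenability. It also holds for amenable discrete Kac algebras, using central Følner vectors, and for duals of amenable groups, using the quasi-central approximate units of [11]. It passes to direct products.

**Theorem.** *Suppose that $\mathbb G$ has trivial scaling group (for instance, is a Kac algebra) and satisfies (7). Let $\alpha$ and $\beta$ be trace-preserving strictly outer actions of $\mathbb G$ on hyperfinite II₁ factors $M$ and $N$. Then $\alpha$ and $\beta$ are cocycle conjugate. That is, there are an isomorphism $\theta:M\to N$ and a unitary $w\in N\bar\otimes A$ with*
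$$(\theta\otimes{\rm id})\alpha(x)=w\beta(\theta(x))w^*,\qquad({\rm id}\otimes\Delta)w=w_{12}(\beta\otimes{\rm id})(w).$$

The discrete and compact Kac cases are due to Masuda and Tomatsu [12]. For classical groups the statement reduces to the uniqueness predicted in [7, Conjecture H], where the case of $\mathbb R$ is proved; see also [13], [14].

*Proof.* We construct an equivariant correspondence, in the sense of [3], and convert it into a link.

**6.1. The correspondence.** The formula $U^\alpha(\hat x\otimes\eta)=\alpha(x)(\hat1\otimes\eta)$ defines an isometry satisfying the corepresentation identity, and such an isometry is unitary [1]. It implements $\alpha$.

Fix an orthonormal basis $(\epsilon_i)$ of $H$ consisting of vectors fixed by $\hat J$, and use subscripts $ij$ for matrix entries in this basis. The antipode takes $(\varphi\otimes{\rm id})(Z)$ to $(\varphi\otimes{\rm id})(Z^*)$, for every corepresentation $Z$ and normal functional $\varphi$ [8]. As the scaling group is trivial, the antipode is transposition in our basis. Consequently *the entries of every corepresentation are self-adjoint*.

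Since $U^\alpha_{ij}\hat x=\widehat{\alpha_{ij}(x)}$, self-adjointness gives
$$\tau(\alpha_{ij}(x)x')=\tau(x\alpha_{ji}(x')). \tag{8}$$
Taking adjoints in $U^\alpha_{ij}x^{\rm op}=\sum_k\alpha_{kj}(x)^{\rm op}U^\alpha_{ik}$ gives
$$U^{\alpha*}(x^{\rm op}\otimes1)U^\alpha=\alpha^\circ(x),\qquad\text{where }\ \alpha^\circ(x)_{ij}=\alpha_{ji}(x)^{\rm op}.$$
Thus $\alpha^\circ(M)\subset M^{\rm op}\bar\otimes A$ is the conjugate of $\alpha(M)$ by $J_M\otimes\hat J$. The same statements hold for $\beta$.

Put $\mathcal K=L^2(M)\otimes H\otimes L^2(N)$, with legs $1,2,3$. Let $M$ act on the left of the first factor, and $N$ on the right of the last. The corepresentation $U=U^\alpha_{10}V_{20}U^\beta_{30}$ on $\mathcal K$ satisfies
$$U(x\otimes1)U^*=\alpha(x),\qquad U^*(y^{\rm op}\otimes1)U=\beta^\circ(y). \tag{9}$$
Let $S$ be the von Neumann algebra generated by $M$, $N^{\rm op}$ and the entries $U_{ij}$. Put $Q=S'$.

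**6.2. The relative commutants.** Strict outerness implies
$$\beta(N)\vee(N^{\rm op}\otimes1)=B(L^2N)\bar\otimes A, \tag{10}$$
and likewise for $\alpha$ (cf. [21]). To see this, let $c\in N\bar\otimes B(H)$ commute with $\beta(N)$. The element $V_{23}^*(\beta\otimes{\rm id})(c)V_{23}$ belongs to $(N\rtimes\mathbb G)\bar\otimes B(H)$ and commutes with $\beta(N)\otimes1$. So it equals $1\otimes1\otimes b$ for some $b$. The middle leg of $(\beta\otimes{\rm id})(c)$ thus lies in $A\cap\hat A'=\mathbb C$. Hence $c=1\otimes c_0$, with $V(1\otimes b)=(1\otimes c_0)V$. Slicing gives $ab=c_0a$ for all $a\in A$, so that $c_0\in A'$. This proves (10).

We also use the consequence $\beta(N)\vee(1\otimes B(H))=N\bar\otimes B(H)$ of biduality [20], and its analogue for $\alpha$.

The unitaries $U^\alpha_{12}$ and $U^{\beta,r}_{32}$ commute. By (6), conjugation by $(U^{\beta,r}_{32})^*U^\alpha_{12}$ takes $U$ to $V_{20}$. It therefore takes $S$ into $M\bar\otimes B(H)\bar\otimes N^{\rm op}$. Conjugating back the commutant of this algebra, we find that $Q$ contains
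$$\alpha^\circ(M)_{12}\qquad\text{and}\qquad\big(({\rm id}\otimes j)\beta(N)\big)_{32}.$$
Evidently $Q$ also contains $\hat A$, acting on leg 2.

By (10) for $\alpha$, conjugated by $U^\alpha$, the algebra $Q\vee M$ contains $B(L^2M)\bar\otimes A$. Since it contains $\hat A$, it contains $B(L^2M\otimes H)$. By biduality it then contains $N$, acting on leg 3. Thus $Q\vee M=(N^{\rm op})'$.

Similarly, $Q\vee N^{\rm op}$ contains $A'\bar\otimes B(L^2N)$, then $B(H\otimes L^2N)$, and then $M^{\rm op}$. Thus $Q\vee N^{\rm op}=M'$, and (L2) holds.

**6.3. Injectivity.** Let $W=V_{20}U^\beta_{30}$. By (6), this corepresentation is equivalent to a multiple of $V$. On $\mathcal K\otimes H$, with the new leg labelled $4$, put
$$C=W^r_{(23)4}W_{(23)4},\qquad D=V_{42}C,\qquad\sigma(s)=D^*(s\otimes1)D .$$
By (7), $D(\zeta\otimes\xi_\nu)-\zeta\otimes\xi_\nu\to0$ for all $\zeta\in\mathcal K$. Hence $({\rm id}\otimes\omega_{\xi_\nu})\sigma(s)\to s$ weakly for every $s\in S$, where $\omega_{\xi_\nu}$ is the vector state.

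By (6),
$$V_{42}^*V_{20}V_{42}=V_{40}V_{20},\qquad CW_{(23)0}V_{40}=V_{40}W_{(23)0}C .$$
Also, with $U$ and $U^r$ acting on $\mathcal K\otimes H_4$, we have $U^rU=U^{\alpha,r}_{14}U^\alpha_{14}C$. It follows that
$$\sigma(x)=x\otimes1,\qquad\sigma(y^{\rm op})=(U^rU)^*(y^{\rm op}\otimes1)U^rU,\qquad(\sigma\otimes{\rm id})(U)=U_{\mathcal K0}V_{40}.$$
By (9) and (6), conjugation by $U_{\mathcal K4}$ takes these three elements to $\alpha(x)$, $({\rm id}\otimes j)\beta^\circ(y)$ and $V_{40}$, respectively. Therefore
$$\sigma(S)\ \subset\ \mathcal D=U^*\big((M\vee N^{\rm op})\bar\otimes B(H)\big)U\ \subset\ S\bar\otimes B(H).$$
The algebra $\mathcal D$ is injective, as $M\vee N^{\rm op}=M\bar\otimes N^{\rm op}$ is. Let $E$ be a conditional expectation of $B(\mathcal K\otimes H)$ onto $\mathcal D$. Any cluster point of the maps
$$T\mapsto({\rm id}\otimes\omega_{\xi_\nu})E(D^*(T\otimes1)D)$$
is a conditional expectation of $B(\mathcal K)$ onto $S$. So $S$ is injective, and hence so is $Q$.

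**6.4. The link.** Let $\mathcal M$ be Shlyakhtenko's algebra [18] generated by $M$ and an $M$-valued semicircular family $(X_i)$ with covariance $E_M(X_ixX_j)=\alpha_{ij}(x)$. By (8), $\tau\circ E_M$ is a faithful normal trace.

We have $L^2(\mathcal M)=\bigoplus_{n\ge0}Y^{\otimes_Mn}$. Here $Y$ is $L^2(M)\otimes H$ with left action $\alpha$, and $X_ix$ corresponds to $\hat x\otimes\epsilon_i$. Left and right multiplication by $X_i$ are each the sum of a creation operator and its adjoint. Define $\mathcal N$, $X_i'$ and $Y'$ from $\beta$ in the same way.

Both $Y\otimes_M\mathcal K$ and $\mathcal K\otimes_NY'$ are identified with $\mathcal K\otimes H$, by sending $X_i\otimes\zeta$ and $\zeta\otimes X_i'$ to $\zeta\otimes\epsilon_i$. The actions of $M$ and $N$ are $\alpha(x)$ and $y^{\rm op}\otimes1$ in the first case, and $x\otimes1$ and $\beta^\circ(y)$ in the second. So, by (9), $U$ is a bimodule isomorphism $\mathcal K\otimes_NY'\to Y\otimes_M\mathcal K$. Iterating it gives an identification of graded $M$-$N$-bimodules,
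$$\mathcal L=L^2(\mathcal M)\otimes_M\mathcal K=\mathcal K\otimes_NL^2(\mathcal N).$$
Let $e$ be the projection onto degree zero.

Let $\ell_i$ and $r_j$ be the left and right creation operators on $\mathcal L$. They commute with $N^{\rm op}$ and with $M$, respectively. On $Y^{\otimes n}\otimes_M\mathcal K$, the operator $r_j$ is $1\otimes(r_j|_{\mathcal K})$. Hence $[\ell_i,r_j]=0$ and $[\ell_i^*,r_j]=U_{ij}e$. Consequently
$$[X_i,(X_j')^{\rm op}]=(U_{ij}-U_{ij}^*)e=0,\qquad eX_i(X_j')^{\rm op}e=U_{ij}e .$$
Thus $\mathcal L$ is an $\mathcal M$-$\mathcal N$-bimodule satisfying (L1). The algebra $Q$ acts on it by $1\otimes q$, and commutes with $\mathcal M$, $\mathcal N^{\rm op}$ and $e$. We have a coarse injective link.

**6.5. The cocycle.** Let $\theta$ and $\Pi$ be given by Theorem 4(b). If $a\in\mathcal M$ and $b\in\mathcal N$ are homogeneous of different degrees, then $eab^{\rm op}e=0$. Applying $\Pi$ gives $\tau(\theta(a)b)=0$. Homogeneous elements are dense in each degree, so $\theta$ preserves the grading. In particular, it maps $Y$ unitarily onto $Y'$, compatibly with the bimodule structures.

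In other words, the matrix with entries $w_{ik}=E_N(\theta(X_i)X_k')$ is a unitary $w\in N\bar\otimes B(H)$, and
$$(\theta\otimes{\rm id})\alpha(x)=w\beta(\theta(x))w^*.$$
For $y\in N$ we have $yX_j'=\sum_kX_k'\beta_{kj}(y)$ in $L^2$. Hence
$$\Pi(U_{ij}e)\hat y=E_N(\theta(X_i)yX_j')=(wU^\beta)_{ij}\hat y .$$
By norm continuity, on $L^2(N)$,
$$({\rm id}\otimes\varphi)(wU^\beta)=\Pi\big(({\rm id}\otimes\varphi)(U)e\big)\qquad(\varphi\in B(H)_*).$$
The right side depends only on $\varphi|_A$, and is multiplicative for convolution. So $wU^\beta$ is a corepresentation of $\mathbb G$. This means exactly that $w\in N\bar\otimes A$ and $({\rm id}\otimes\Delta)w=w_{12}(\beta\otimes{\rm id})(w)$. $\square$
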